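\documentclass[twoside,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}
\usepackage{dsfont}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathds R}
\newcommand{\Z}{\mathds Z}
\newcommand{\F}{\mathds F}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem*{defin_intro}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}

\title[Potential wells with finitely many periodic orbits]{Brake orbits and rotations in potential wells with finitely many periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
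Using a product on the cohomology of spaces of paths, we prove that a nondegenerate mechanical system in an $n$-dimensional potential well has infinitely many periodic orbits as soon as one of them is not a brake orbit. For $n=3$ there are exactly three periodic orbits or infinitely many. No convexity or symmetry of the potential is assumed. For degenerate systems we prove that there are at least $n$ brake orbits or infinitely many periodic orbits, under a restriction on the Jordan blocks of the brake orbits alone.
\end{abstract}

\maketitle

\section{Introduction}
A harmonic oscillator with $n$ pairwise incommensurable frequencies has exactly $n$ periodic orbits of each positive energy. All of them are elliptic, and each one swings between two points of rest. One expects that no potential well has fewer periodic orbits, and that every well with finitely many resembles the oscillator. For $n\ge3$, the known results in this direction require convexity of the energy level in phase space, or else pinching or index conditions. A general potential well satisfies none of these. In this paper we use instead two properties common to all mechanical systems: they are reversible, and their kinetic energy is positive.

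\subsection{Neutral brake orbits}
Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge2$, let $V:M\to\R$ be smooth, and consider the solutions of energy $E$ of:
\begin{equation}\label{eq:system}
\tfrac{\mathrm D}{\mathrm dt}\dot q=-\nabla V(q).
\end{equation}
\emph{We assume throughout that $E$ is a regular value of $V$, and that the well $\Omega=\{V\le E\}$ is diffeomorphic to a closed $n$-ball.} Let $\Sigma\subset T^*M$ be the energy level, and let $L=\partial\Omega\times\{0\}\subset\Sigma$. Periodic orbits are counted as subsets of $\Sigma$. A periodic orbit is a \emph{brake orbit} if it meets $L$, and a \emph{rotation} otherwise. The reversal $(q,p)\mapsto(q,-p)$ preserves each brake orbit and sends each rotation to a different one.

The \emph{multipliers} of an orbit are the $2n-2$ eigenvalues of its linearized Poincar\'e map. The orbit is \emph{nondegenerate} if no multiplier is a root of unity. It is \emph{irrationally elliptic} if, in addition, this map is diagonalizable with spectrum on the unit circle.

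A \emph{chord} is a piece of trajectory with both endpoints in $L$. A brake orbit $x$ meets $L$ at two points $x_\pm$, and it carries the chords $x^m_\pm$, $m\ge1$, which start at $x_\pm$ and make $m$ half oscillations. For a chord $c$, let $P_c$ be the linearized Poincar\'e map at $c(0)$ of the closed trajectory that runs along $c$ and back. Set:
\[
b(c)=\dim\big(T_{c(0)}L\cap\ker(P_c-1)\cap\mathrm{im}(P_c-1)\big).
\]
Let $\mathrm{cp}(c)$ be the number of interior instants of $c$ that are conjugate to the initial one for the linearization of \eqref{eq:system}, counted with multiplicity.

\begin{defin_intro}
A brake orbit is \emph{neutral} if it carries a chord $c$ with $b(c)>\mathrm{cp}(c)$.
\end{defin_intro}

Every instant of rest is conjugate to the initial one, so $\mathrm{cp}(x_\pm^m)\ge m-1$, while $b\le n-1$. Thus a neutral orbit must have a \emph{nontrivial Jordan block} at a root of unity of order less than $n$. Nondegenerate orbits are not neutral. Neither are orbits whose linearized Poincar\'e map is diagonalizable, however degenerate they are.

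\begin{teoA}
Assume that there are finitely many brake orbits of energy $E$, none of them neutral. Then there are at least $\min\{n,3\}$ of them, and at least two are irrationally elliptic. The actions $\oint p\,\mathrm dq$ of any two nondegenerate brake orbits are incommensurable.
\end{teoA}

More precisely, we prove that all sublevels of the action have the mod $2$ homology of spheres, as they do for the oscillator; see Corollary~\ref{thm:rankone}.

\subsection{Periodic orbits}
Seifert \cite{seifert} asked whether there are always $n$ brake orbits. Liu and Zhang \cite{LZ} proved this in the even convex case. Giamb\`o, Giannoni and Piccione obtained two brake orbits in \cite{GGP2}. In \cite{GGP}, which is our starting point, they obtained $n$ of them under transversality, non-focality and nondegeneracy assumptions. A proof of the general case is announced in their preprint \cite{GGP3}. We make no use of it; it does not concern stability, rotations, or the existence of infinitely many orbits.

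\begin{teoB}
Assume that there are finitely many periodic orbits of energy $E$, and that no brake orbit is neutral. Then there are at least $n$ brake orbits. Moreover, all iterates of all rotations have trivial critical groups; in particular, $1$ is a multiplier of every rotation.
\end{teoB}

Hence, in the absence of neutral brake orbits, there are always at least $n$ periodic orbits, and \emph{a single rotation without the multiplier $1$ forces infinitely many}. Nothing is assumed on the indices or on the degeneracy of the other rotations.

The closest earlier result is due to \c Cineli, Ginzburg and G\"urel \cite{CGG}. They proved that a dynamically convex star-shaped hypersurface of $\R^{2n}$ carries at least $n$ periodic orbits, and that its filtered symplectic homology is one-dimensional when there are finitely many. \emph{Dynamical convexity} \cite{HWZ} means that all periodic orbits have Conley--Zehnder index at least $n+1$. It fails, for instance, in a well with a narrow neck. For $n=2$ and under dynamical convexity, the relation between nonsymmetric orbits and infinitely many orbits was studied by Frauenfelder and Kang \cite{FK}.

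\subsection{The $n$-or-$\infty$ conjecture}
It is conjectured that a star-shaped hypersurface of $\R^{2n}$ carries exactly $n$ periodic orbits or infinitely many. This is known for $n=2$ \cite{HWZ,CHHL}. For $n\ge3$, the results of \cite{CGG,CGG2} assume nondegeneracy and dynamical convexity. For potential wells, the second assumption turns out to be a consequence of finiteness.

\begin{teoC}
Assume that there are finitely many periodic orbits of energy $E$, all nondegenerate. Then all of them are brake orbits, and the flow on $\Sigma$ is dynamically convex. Their number is at least $n$ and at most $\max\{n,2n-3\}$.
\end{teoC}

The upper bound is obtained by applying \cite[Theorem~A]{CGG2}, once dynamical convexity is proved.

\begin{corD}
In a three-dimensional well whose periodic orbits of energy $E$ are nondegenerate, either there are exactly three of them, and they are brake orbits, or there are infinitely many.\qed
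\end{corD}

\begin{rem}
We do not prove Seifert's conjecture in general. Neutral orbits are not covered, and Theorem~B gives no count of brake orbits when there are infinitely many rotations. See Section~\ref{sub:discussion}.
\end{rem}

We use homogeneous generating functions, as in \cite{chaperon,givental,allais}. The use of the Smith inequality together with a uniform vanishing property comes from \cite{shelukhin,CGG}, and index recurrence from \cite{LongZhu}. Our product is a version of the one of Goresky and Hingston \cite{GH}; invertible classes were used for periodic flows by Uebele \cite{uebele}. The new step is a proof of invertibility. Positivity of the kinetic energy produces a class whose multiplication is an isomorphism at certain large actions. Time reversal carries this property down to small actions, where it says that the class is invertible. Invertibility is then transferred from paths to loops, where it replaces dynamical convexity.

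\section{Variational theory for brake orbits}
\subsection{The discrete action}
Identify $\Omega$ with the unit ball of $\R^n$, and let $\mathcal H=K+V$ be the Hamiltonian, $K$ being the kinetic energy. For the Liouville field $Z=\epsilon q\,\partial_q+(1-\epsilon)p\,\partial_p$ we have $Z\mathcal H=2(1-\epsilon)K+\epsilon\, q\cdot\partial_q\mathcal H$. Since $q\cdot\partial_q\mathcal H>0$ near $L$, this is positive on $\Sigma$ for small $\epsilon>0$ (cf.\ \cite{weinstein}). The flow lines of $Z$ in $\R^{2n}\setminus\{0\}$ will be called \emph{rays}. The projection of $\Sigma$ to the sphere of rays is a covering, hence a diffeomorphism. Define $H$ by $H|_\Sigma=1$ and $ZH=H$. It is even in $p$, and its flow $\varphi^t$ commutes with that of $Z$. On $\Sigma$, it has the trajectories of \eqref{eq:system}, and the duration of a chord or of a periodic orbit is its action.

For small $|t|$, the map $z\mapsto w=\frac12(z+\varphi^tz)$ is a diffeomorphism of $\R^{2n}\setminus\{0\}$, and there is a unique function $f_t$ with $Zf_t=f_t$ and $\varphi^tz-z=(\partial_pf_t,-\partial_qf_t)(w)$. It is $C^1$ on $\R^{2n}$, smooth off the origin and even in $p$. Moreover $f_{-t}=-f_t$ and $\partial_tf_t(w)=H(z)$.

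A \emph{word} is a sequence $\sigma=(t_1,\dots,t_k)$ of such small times. We write $|\sigma|=\sum t_h$, and $\bar\sigma$ for the reversed word. Let $\mathcal V_k$ be the space of chains $(q_0,p_1,q_1,\dots,p_k,q_k)$ in $\R^n$, and let $\mathcal W_k=\{q_0=q_k\}$. Set:
\[
F_\sigma=\sum_{h=1}^k\Big[p_h\cdot(q_h-q_{h-1})-f_{t_h}(w_h)\Big],\qquad w_h=\Big(\frac{q_{h-1}+q_h}2,\,p_h\Big).
\]
Let $z_h^-$ and $z_h^+=\varphi^{t_h}z_h^-$ be the two points with midpoint $w_h$. A computation gives:
\begin{equation}\label{eq:jump}
z_h^+-z_{h+1}^-=\big(-\tfrac12(\partial_{p_h}F_\sigma+\partial_{p_{h+1}}F_\sigma),\ \partial_{q_h}F_\sigma\big).
\end{equation}
The derivatives in $q_0$ and $q_k$ are, up to sign, the momenta of $z_1^-$ and $z_k^+$. Thus the critical rays of $F_\sigma$ on $\mathcal V_k$ are the chords of duration $|\sigma|$, and those on $\mathcal W_k$ are the closed trajectories of duration $|\sigma|$. Zero and negative durations are allowed. By homogeneity, the only critical value is $0$. Reading a chain backwards and changing the signs of the $p_h$ takes $F_\sigma$ to $F_{\bar\sigma}$; we call this map \emph{reversal}. Without the change of signs, it takes $F_\sigma$ to $-F_{-\bar\sigma}$.

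Cohomology has coefficients in $\F_2$ unless otherwise stated. With $O_\sigma=\{F_\sigma<0\}$, define:
\[
A^i(\sigma)=H^{i+nk}(\mathcal V_k,O_\sigma),\qquad B^i(\sigma)=H^{i+nk}(\mathcal W_k,O_\sigma\cap\mathcal W_k).
\]
These are cohomology groups with supports in $\{F_\sigma\ge0\}$, or equivalently the Borel--Moore homology groups of this set. A \emph{level} of $A$ (of $B$) is the duration of a chord (of a closed trajectory). If $\sigma\le\sigma'$ entrywise, then $O_\sigma\subset O_{\sigma'}$. The restriction $A(\sigma')\to A(\sigma)$ is an isomorphism when $\big[|\sigma|,|\sigma'|\big[$ contains no level, and likewise for $B$. The words with given $k$ and $|\sigma|$ form a convex set, so their groups are canonically identified.

The function $F_{\sigma\sigma'}$ is the restriction of $F_\sigma\oplus F_{\sigma'}$ to $\mathcal V_{k+k'}\subset\mathcal V_k\times\mathcal V_{k'}$. Hence the cross product followed by restriction gives an associative product
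\[A^i(\sigma)\otimes A^{i'}(\sigma')\longrightarrow A^{i+i'}(\sigma\sigma').\]
For $B$, restrict the cross product to the pairs of loops with the same base point, and apply the Gysin map of the inclusion of this space in $\mathcal W_{k+k'}$. This gives a product $B^i\otimes B^{i'}\to B^{i+i'+n}$. Gysin maps commute with transversal restrictions. Therefore this product is associative, and the Gysin map
\[G:B^i(\sigma)\longrightarrow A^{i+n}(\sigma)\]
of $\mathcal W_k\subset\mathcal V_k$ is multiplicative. All these maps commute with restrictions.

For the one-letter word $(0)$, both $A$ and $B$ are one-dimensional. Multiplication by the generator, on either side, is an isomorphism. Indeed, the new variable $p$ occurs only in a term $p\cdot\xi$, with $\xi$ the difference of two consecutive $q_h$. Over $\{\xi\ne0\}$, the set $\{F\ge0\}$ is a bundle of closed half-spaces, which has no Borel--Moore homology. Over $\{\xi=0\}$ it is the old set times $\R^n$.

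Appending zeros on the right, we obtain groups $A(t)$ and $B(t)$ for all $t\in\R$, with restriction maps from larger to smaller $t$. Left multiplication by a class $u\in A(\sigma)$ gives maps $A(t)\to A(t+|\sigma|)$ that commute with restrictions; likewise for $B$. We identify groups that are not separated by a level.

\begin{prop}\label{thm:formal}
The following hold.
\begin{itemize}
\item[(a)] For small $|t|$, $A(t)$ and $B(t)$ are one-dimensional. For $t>0$ both lie in degree $n$. For $t\le0$ they lie in degrees $0$ and $-n$, and multiplication by the generator is an isomorphism on $A(t')$, resp.\ $B(t')$, whenever $\left[t'+t,t'\right[$ contains no level.
\item[(b)] There is $C>0$ such that $A(t+C)\to A(t)$ and $B(t+C)\to B(t)$ vanish for all $t$.
\item[(c)] If $t$ is not a level, then $A^i(t)$ is dual to $A^{n-i}(-t)$, and $B^i(t)$ to $B^{-i}(-t)$. For $0\ne v\in A(t)$ and small $\tau>0$ there is $v'\in A(\tau-t)$ with $v'v\ne0$.
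\item[(d)] If $2t$ is not a level, then $\dim A(2t)\ge\dim A(t)$, and likewise for $B$.
\end{itemize}
\end{prop}
\begin{proof}
Let $H^0$ be the homogeneous function associated with the unit sphere. Its levels do not depend on $\epsilon$. So its groups can be computed for $\epsilon=\frac12$, when $F_\sigma$ is a quadratic form. They are one-dimensional, they have the degrees stated in (a), and their degree tends to $-\infty$ with $t$. For small $|t|$ one can deform $H$ to $H^0$ without meeting a level. This proves (a), because the generator for $t\le 0$ is the restriction of the generator $e$ at $t=0$.

For small $\tau>0$ we have $f_\tau\ge f^0_{\kappa\tau}\ge0$, where $\kappa=\frac12\min H/H^0$. Hence $A(0)\to A(-C)$ factors through the group of $H^0$ at $-\kappa C$. For large $C$ it kills $e$, by degree. Multiplying by $e$ gives (b). The same argument applies to $B$.

The first claim of (c) is Alexander duality. It is realized by the cup product, with values in $H^*(\mathcal V_k,\mathcal V_k\setminus\{0\})$, of classes supported in $\{F_\sigma\le0\}$ and $\{F_\sigma\ge0\}$, after these cones are pushed slightly into their interiors. The pairs formed by a chain read backwards and the chain itself make up a copy of $\mathcal V_k$ in $\mathcal V_{2k}$, and this cup product is the restriction of $v'v$ to that copy. There $F_{(-\bar\sigma)\sigma}=0$. So, after a small increase of the word and a small push, the copy is a cycle relative to $O$. Thus the duality pairing factors through $v'v\in A(\tau)$.

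Reversal is an involution of $(\mathcal V_{2k},O_{\sigma\bar\sigma})$ with fixed pair $(\mathcal V_k,O_\sigma)$. The shift by $k$ steps plays the same role for $\sigma\sigma$ and $\mathcal W_{2k}$. So (d) is the Smith inequality \cite{bredon}.
\end{proof}

\subsection{Critical groups}
From now on the brake orbits are finite in number, and so are the periodic orbits whenever $B$ is used. Let $a_x$ be the duration of $x^1_\pm$, and $a_0=\min a_x$.

For a chord $c$, let $i(c)+nk$ be the Morse index of $F_\sigma$ at $c$, and let $j(c)-i(c)$ be its nullity, which includes the direction of the ray. For a closed trajectory $\gamma$, let $\iota(\gamma)+nk$ be the Morse index on $\mathcal W_k$. These numbers do not depend on the word.

Increase all entries of $\sigma$ at the same rate. Near a critical ray, the sets $O$ are then the sublevels of a smooth function $\mathcal T$ on the space of rays, whose Hessian is a positive multiple of that of $F_\sigma$. Let $C^i(c)$ be the critical group of $\mathcal T$ at $c$ in degree $i+nk$; see \cite{chang,GM}. At a level $t$, for small $\tau>0$, we have an exact sequence:
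\begin{equation}\label{eq:exact}
A^i(t+\tau)\to A^i(t)\to\bigoplus_cC^i(c)\to A^{i+1}(t+\tau)\to A^{i+1}(t),
\end{equation}
where $c$ ranges over the chords of duration $t$. The second map sends a class to its \emph{germs} at the critical points. There is a similar sequence for $B$, with the groups $C^i(\gamma)$ of the critical circles.

The group $C^i(c)$ vanishes unless $i(c)\le i\le j(c)-1$. It is nonzero in the lowest (highest) of these degrees exactly when $\mathcal T$ has a local minimum (maximum) on the characteristic manifold, and then $\dim C(c)=1$. A germ in degree $i(c)$ is determined by its value $\langle v,c\rangle\in\F_2$ on a small disk through $c$ in a maximal negative subspace of the Hessian.

\begin{lem}\label{thm:local}
Let $N$ be a multiple of the orders of all roots of unity that are multipliers of brake orbits.
\begin{itemize}
\item[(a)] Let $c,c'$ be consecutive chords of durations $t,t'$, and let $v\in A(t)$, $v'\in A(t')$. If the germ of $v$ at $c$ or that of $v'$ at $c'$ vanishes, so does the germ of $vv'$ at $cc'$. If $i(cc')=i(c)+i(c')$, and $v,v'$ have degrees $i(c),i(c')$, then $\langle vv',cc'\rangle=\langle v,c\rangle\langle v',c'\rangle$.
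\item[(b)] The nullity of $x^m_\pm$, and the group $C(x^m_\pm)$ shifted by $i(x^m_\pm)$, depend on $m$ only through $\gcd(m,N)$.
\item[(c)] $\dim C(x^m_+)+\dim C(x^m_-)$ is even.
\item[(d)] The Poincar\'e polynomial of $C(\gamma)$ is $(1+X)$ times a polynomial with nonnegative integer coefficients, and $\dim C(\gamma)$ is bounded independently of $\gamma$.
\end{itemize}
\end{lem}
\begin{proof}
The first claim of (a) follows from the definition of the product. For the second, a maximal negative subspace for $cc'$ is also one for $F_\sigma\oplus F_{\sigma'}$. So it can be deformed, through negative subspaces, to a direct sum.

For $m'\mid m$, repeated reflection embeds the chains for $x^{m'}_\pm$ in those for $x_\pm^m$. The image is the fixed space of a dihedral group acting on closed chains, so the gradient is tangent to it. The nullity of a chord $c$ is $1+\dim\big(TL\cap\ker(P_c-1)\big)$, which is the same for $m$ and for $m'=\gcd(m,N)$. Under these two conditions the critical groups agree up to the shift by the index \cite{GM}. This is (b).

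For odd $m$, reversal exchanges $x^m_+$ and $x^m_-$. It fixes $x^{2m}_\pm$, and the fixed space near this point consists of the chains near $x^m_\pm$. So $C(x_\pm^{2m})$ and $C(x^m_\pm)$ have the same Euler characteristic modulo $2$. This gives (c).

For a closed chain near $\gamma$, let $(g_h,g'_h)$ be the mean of $(\partial_qH,\partial_pH)$ on the segment from $z_{h+1}^-$ to $z_h^+$. Since $\sum_h\big(H(z_h^+)-H(z_{h+1}^-)\big)=0$, formula \eqref{eq:jump} shows that the vector field $\dot q_h=g'_h$, $\dot p_h=-\frac12(g_{h-1}+g_h)$ annihilates $F_\sigma$. Use at each point the word for which $F_\sigma$ vanishes there. We obtain a vector field that preserves $\mathcal T$ and has the critical circle as a closed orbit. So $C(\gamma)$ is the cohomology of a mapping torus, and the Wang sequence gives the first claim of (d). The critical groups of a transversal slice have bounded dimension, by the argument for (b) with cyclic groups in place of dihedral ones.
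\end{proof}

\subsection{Indices}
Let $c$ be a chord of positive duration with $k$ steps, and let $c^M$ be the chord with the same origin and $M$ times its duration. For $\theta\in\R/\Z$, consider the Hessian along the closed trajectory $c^2$, on complex chains that are multiplied by $e^{2\pi\sqrt{-1}\theta}$ after one turn. Let $\Lambda(\theta)+2nk$ be its index. This is Bott's function \cite{bott,long}, and it is even. For $\theta\ne0$ the nullity of the form is $\dim\ker(P_c-e^{2\pi\sqrt{-1}\theta})$, and this bounds the jump of $\Lambda$ at $\theta$. Let $\Theta_c$ consist of $\frac12$ and of the $\theta\in\left]0,\frac12\right[$ with nonzero nullity. On $\left]0,\frac12\right[\setminus\Theta_c$ write:
\[
\Lambda=\sum_{\theta\in\Theta_c}\beta_\theta\,\mathds 1_{]0,\theta[},\qquad\text{and set}\quad\Delta(c)=\sum_{\theta\in\Theta_c}\beta_\theta\,\theta .
\]
Chains for $c^M$ are the symmetric closed chains for $c^{2M}$. So Fourier decomposition gives:
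\begin{equation}\label{eq:bott}
i(c^M)=i_M+\sum_{0<h<M/2}\Lambda(h/M),\qquad \iota(c^{2M})=\sum_{h=0}^{M-1}\Lambda(h/M).
\end{equation}
Here $i_M=i(c)$ for odd $M$, and $i_M$ is the same for all even $M$. The nullities decompose in the same way. In particular $i(c^M)/M\to\Delta(c)$. As $\mathcal V_{k+k'}$ has codimension $n$ in $\mathcal V_k\times\mathcal V_{k'}$, the number $i$ is subadditive and $j-n$ is superadditive under concatenation. Hence:
\begin{equation}\label{eq:mean}
\Delta(c)\le i(c),\qquad j(c)\le\Delta(c)+n.
\end{equation}
The next lemma is where the kinetic energy enters.

\begin{lem}\label{thm:twist}
We have $i(c)\ge1$. If $b(c)\le\mathrm{cp}(c)$, then $j(c)\le\Lambda(0^+)$.
\end{lem}
\begin{proof}
Write $j(c)=i(c)+1+\nu$. Consider $H_\alpha=H+\alpha(H-1)^2$ near $\Sigma$, for $\alpha\ge0$, and define the Hessians along $c$ with $H_\alpha$ in place of $H$. The linearized flow becomes $v\mapsto\mathrm d\varphi^tv+2\alpha t\,\mathrm dH(v)X_H$. This does not change the nullities for $\theta\ne0$, so it does not change $\Lambda(0^+)$. For every $\alpha>0$ it removes exactly the direction of the ray from the kernel on $\mathcal V_k$. At $\alpha=0$, the $\alpha$-derivative of the Hessian is negative in that direction. Thus for $\alpha>0$ the index of $c$ is $i(c)+1$.

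The function $H-1$ is a positive multiple of $\mathcal H-E$. So, along $\Sigma$, the form $\partial_p^2H$ is positive definite on $\ker\partial_pH$. Fix $\alpha$ so large that $\partial^2_pH_\alpha$ is positive definite. By the Morse index theorem, the Hessian on chains with $q_0=q_k=0$ has index $nk$ plus the number of interior conjugate instants (see \cite{RS} for discrete actions). Indeed, it has index $nk$ on a short interval, and as the interval grows its derivative on the kernel is $-\partial_p^2H_\alpha$. The number of conjugate instants is $\mathrm{cp}(c)$: the vertical space at $c(0)$ is tangent to $\Sigma$ and contains $X_H$, so its transport along $c$ depends only on $\Sigma$.

It follows that $i(c^M)+1\ge\mathrm{cp}(c^M)\ge M-1$. So $\Delta(c)\ge1$, and $i(c)\ge1$ by \eqref{eq:mean}.

Split closed chains into symmetric and antisymmetric ones. For $H_\alpha$ this gives $\Lambda(0)=i(c)+1+\mathrm{cp}(c)$. The space $\ker(P_c-1)$ is the sum of the two eigenspaces of the reversal, which are isotropic, and the one in $TL$ has dimension $\nu$. Its radical for the symplectic form is its intersection with $\mathrm{im}(P_c-1)$. Hence it contains a symplectic subspace of dimension $2(\nu-b(c))$, on which $P_c$ is the identity. The splitting number $\Lambda(0^+)-\Lambda(0)$ depends only on the monodromy, is nonnegative and additive under direct sums, and equals $1$ for the identity of a plane \cite[Chapter~9]{long}. Therefore:
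\[\Lambda(0^+)\ge i(c)+1+\mathrm{cp}(c)+\nu-b(c)\ge j(c).\qedhere\]
\end{proof}

Fix $C$ as in Proposition~\ref{thm:formal}, and an integer $l_0>2+C/a_0$. Take $N$ in Lemma~\ref{thm:local} divisible by $4\,l_0!$ times each of the orders. A number $T>1/\eta$ is \emph{$\eta$-recurrent} if for each brake orbit $x$ there is $m_x\in N\Z$ such that:
\[
|\ell_x|<\eta,\quad\text{where }\ell_x=m_xa_x-T,\qquad\mathrm{dist}\big(\tfrac12m_x\theta,\Z\big)<\eta\quad\text{for all }\theta\in\Theta_{x^1_+}.
\]
A statement holds for \emph{fine} $T$ if it holds for all $\eta$-recurrent $T$ when $\eta$ is small enough.

By Kronecker's theorem, the $\eta$-recurrent numbers have bounded gaps. Subtracting $T$ from a much larger and much finer recurrent number, we get a \emph{mirror} of $T$: an arbitrarily large recurrent $T'$ whose errors are as close as we wish to the opposites of those of $T$.

The chords $x^{m_x}_\pm$ form the \emph{window} of $T$. Let $D_x$ be the integer nearest to $m_x\Delta(x^1_+)$; it is additive in $T$. The \emph{type} of $T$ is the list of the signs of the differences $\ell_x-\ell_y$, and of the differences between the $m_x\theta$ and their nearest integers. There are finitely many types. Finally, set $\delta=a_0/8$ and $T^\pm=T\pm\delta$.

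\begin{lem}\label{thm:recurrence}
Assume that no brake orbit is neutral. For fine $T$, $m=m_x$ and $1\le l\le l_0$:
\[
j(x_\pm^{m-l})\le D_x\le i(x_\pm^m),\qquad j(x^m_\pm)\le D_x+n,\qquad i(x_\pm^{m+l})\ge D_x+1.
\]
Moreover, let $S_x$ be the sum of the $\beta_\theta$ over those $\theta\in\Theta_{x^1_+}$ for which $m\theta$ is smaller than its nearest integer. Then $i(x^m_\pm)-D_x+S_x$ and $\iota(x^m_\pm)-D_x+2S_x$ do not depend on $T$.
\end{lem}
\begin{proof}
The bounds for $x^m_\pm$ follow from \eqref{eq:mean}. Let $c=x^l_\pm$ and $M=m/l$, which is even. For $\theta\in\Theta_c$, the number $M\theta$ is close to an integer $r_\theta$, and $D_x=\sum\beta_\theta r_\theta$. The numbers $(M+1)\theta$ and $(M-1)\theta$ are not integers, and their integer parts are $r_\theta$ and $r_\theta-1$. By \eqref{eq:bott}:
\[
i(c^{M+1})=D_x+i(c),\qquad j(c^{M-1})=D_x+j(c)-\Lambda(0^+).
\]
Now apply Lemma~\ref{thm:twist}. The last claim is also read off from \eqref{eq:bott}, since the rational angles contribute constants.
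\end{proof}

\section{Proof of Theorem~A}
In this section there are finitely many brake orbits, none of them neutral.

\subsection{From large to small actions}
Fix $s\in\R$. For $t$ such that $t$ and $t+s$ are not levels, let $\mathcal P(t)$ be the following statement: for some field $\mathds K\supset\F_2$ and some $u\in A(s)\otimes\mathds K$, left multiplication by $u$ is an isomorphism $A(t)\otimes\mathds K\to A(t+s)\otimes\mathds K$. This says that a determinant, which is a polynomial in the coordinates of $u$, is not zero. So a single $u$ serves for finitely many such $t$.

\begin{lem}\label{thm:descent}
$\mathcal P(2t)$ and $\mathcal P(2t+s)$ together imply $\mathcal P(t)$. Hence, if $\mathcal P(2^rt+hs)$ holds for $0\le h<2^r$, then $\mathcal P(t)$ holds.
\end{lem}
\begin{proof}
We use coefficients in $\mathds K$. Let $u\in A(\rho)$, with $|\rho|=s$, serve for both assumptions, and let $\bar u\in A(\bar\rho)$ be its reversal. Reversal turns left multiplication by $u$ into right multiplication by $\bar u$. So for $|\sigma|=t$ the map
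\[
\Phi:A(\sigma\bar\sigma)\longrightarrow A(\rho\sigma\bar\sigma\bar\rho),\qquad v\longmapsto uv\bar u
\]
is an isomorphism. The class $u\times\bar u$ is represented by an invariant tensor of cocycles, so it lifts to Borel cohomology for the involution that exchanges the two factors. Multiplication by this lift gives a map $\widetilde\Phi:\mathcal M\to\mathcal M'$ between the Borel cohomologies of the two pairs with respect to reversal. These are finitely generated graded modules over $H^*(B\Z_2)=\mathds K[w]$, and $\widetilde\Phi$ is linear, although not necessarily homogeneous.

The maps $\widetilde\Phi$ and $\Phi$ form a morphism between the exact couples given by the Gysin sequences $\mathcal M\xrightarrow{w}\mathcal M\to A\to\mathcal M$. It is an isomorphism on the first page of the associated Bockstein spectral sequences. So it is an isomorphism on the last page, which is $\mathcal M/(w\mathcal M+\text{torsion})$. Therefore $\widetilde\Phi$ becomes an isomorphism over $\mathds K(w)$.

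By the localization theorem \cite{bredon}, over $\mathds K(w)$ we may restrict to the fixed pairs, which are those of the words $\sigma$ and $\rho\sigma$. There $\widetilde\Phi$ is left multiplication by an element of $A(\rho)\otimes\mathds K[w]$, namely the restriction of the lift to the diagonal. This is $\mathcal P(t)$. The second claim follows by induction on $r$.
\end{proof}

\subsection{An invertible class}
Let $T$ be fine. By Proposition~\ref{thm:formal}(b) and \eqref{eq:exact}, if $A^i(T^-)\ne0$ then there are two chords with durations within $C$ of $T^-$: a chord $x^{m_x-l}_\pm$, $l\ge1$, with $C^{i-1}\ne0$, and a chord $y_\pm^{m_y+l'}$, $l'\ge0$, with $C^i\ne0$. Lemma~\ref{thm:recurrence} gives $D_y\le i\le D_x$. By \eqref{eq:mean}, $i$ is within a bounded distance of both $D_x$ and $D_y$.

Now $D_x=D_y$ if $x$ and $y$ have the same ratio $\Delta(x^1_+)/a_x$, and otherwise $|D_x-D_y|$ tends to infinity with $T$. We conclude that \emph{$A(T^-)$ is concentrated in the degrees $D_x$}. For the same reason, among the chords with durations in $[T^-,T^-+C]$, none has a critical group in a degree $D_x-1$. The only ones that can have a critical group in a degree $D_x$ are those of the window with $i(x^{m_x}_\pm)=D_x$. Let $Y$ be the set of their labels $(x,\pm)$. It depends only on the type of $T$.

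Thus a nonzero class $v\in A(T^-)$ extends uniquely, in the same degrees, up to some level of the window, at which it has a nonzero germ. Its \emph{leading vector} in $\F_2^Y$ has the entries $\langle v,c\rangle$ for the chords $c\in Y$ at that level, and zero elsewhere. Let $\mathcal E(T)\subset\F_2^Y$ be the span of the leading vectors. It is the graded space of the filtration of $A(T^-)$ by levels, so it has the same dimension as $A(T^-)$.

If $T_1$ and $T_2$ are fine and have the same type, then $T_1+T_2$ has that type, and the indices of the chords in $Y$ add. By Lemma~\ref{thm:local}(a):
\begin{equation}\label{eq:leading}
\mathcal E(T_1)\cdot\mathcal E(T_2)\subset\mathcal E(T_1+T_2),
\end{equation}
where vectors are multiplied entrywise.

\begin{prop}\label{thm:invertible}
For fine $T$, the group $A(T^-)$ is one-dimensional. If $u$ is its generator and $D$ its degree, then $A^{D+n}(T^+)\ne0$, and there is $u'\in A(-T^+)$ such that $uu'$ and $u'u$ both generate $A(-2\delta)$.
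\end{prop}
\begin{proof}
Let $d$ be the largest value of $\dim A(T^-)$ that is attained by $\eta$-recurrent numbers for arbitrarily small $\eta$. Consider any sequence of such numbers with $\eta\to0$. After passing to a subsequence, all have the same type and the same space $\mathcal E$, of dimension $d$.

Fix a member $T_0$ far along the sequence, and choose $r$ with $t_0=2^{-r}T_0^-<\delta$. Then let $T$ be a much later member, $\eta$-recurrent with $2^r\eta$ much smaller than $t_0$, than $\delta$, and than the nonzero differences $|\ell_x-\ell_y|$ of $T_0$. The numbers $T_h=T_0+hT$, $0\le h\le 2^r$, are then fine, have the same type, and satisfy $\dim A(T_h^-)\le d$.

Every vector of $\F_2^Y$ is idempotent. So \eqref{eq:leading} gives $\mathcal E\subset\mathcal E(T_h)$ by induction, and equality holds by dimension. In particular $\mathcal E$ is closed under products. Write $\mathcal E=\bigoplus_J\mathcal E_J$ according to levels. Each $\mathcal E_J$ is a finite Boolean ring, so it has an identity. Let $u_J\in A(T^-)$ have this identity as its leading vector.

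Set $s=T-2\eta$, and regard the $u_J$ as elements of $A(s)$. Multiplication by $u_J$ maps $A(T_h^-)$ to $A(T_{h+1}^-)$. It respects the filtrations: it moves each level of the window of $T_h$ to within $3\eta$ of the corresponding level for $T_{h+1}$, and distinct levels are much farther apart. By Lemma~\ref{thm:local}(a), it induces the identity on the graded piece $\mathcal E_J$. Hence the determinant of multiplication by $\sum_J\lambda_Ju_J$ on each graded piece is a nonzero polynomial in the $\lambda_J$. This proves $\mathcal P(T_0^-+hs)$ for $0\le h<2^r$.

By Lemma~\ref{thm:descent}, $\mathcal P(t_0)$ holds. The group $A(t_0)$ is generated by a class $\omega$ of degree $n$. So there is a homogeneous $u\in A(s)$, of some degree $D$, with
\[0\ne u\omega\in A^{D+n}(s+t_0)=A^{D+n}(T^+).\]
By Proposition~\ref{thm:formal}(c), there is $u'\in A(\tau-s-t_0)=A(-T^+)$ with $u'u\omega\ne0$. Thus $u'u$ is the generator of $A(\tau-t_0)$. By Proposition~\ref{thm:formal}(a), $uu'u\ne0$, so $uu'$ is the generator too. Multiplication by $uu'$ is then injective on $A(s)$, and it factors through $A(\tau-t_0)$. Hence $d=1$.

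By Proposition~\ref{thm:formal}(a,d), $A(T^-)$ is never zero. So every sequence of recurrent numbers with $\eta\to0$ eventually attains the value $d$. We have shown that each such sequence has a member that satisfies the conclusion. Therefore all fine $T$ do.
\end{proof}

\begin{cor}\label{thm:rankone}
$\dim A(t)=1$ for all $t$. At each nonzero level, the critical groups either all vanish, or have total dimension $2$ and come from a single brake orbit. In the second case the generator of $A(t)$ has a nonzero germ.
\end{cor}
\begin{proof}
Suppose $\dim A\ge2$ on an interval $I$ of positive numbers. Then the same holds on $2^rI$, off the levels. For large $r$ this interval contains $T^-$ for some fine $T$, a contradiction. The lower bound follows from Proposition~\ref{thm:formal}(a,d), and negative $t$ are covered by duality. The rest follows from \eqref{eq:exact} and Lemma~\ref{thm:local}(c).
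\end{proof}

\subsection{Two elliptic orbits}
Call a level \emph{visible} if its critical groups are not all zero. By Lemma~\ref{thm:local}(b), whether the level of $x$ in a window is visible does not depend on $T$. By duality, it does not depend on the sign of the duration either.

\begin{prop}\label{thm:elliptic}
Let $T$ be fine. Let $y$ and $z$ be the orbits at the first and at the last visible level of its window. Then $y$ and $z$ are irrationally elliptic, and:
\[
i(y_\pm^{m_y})=D,\quad\iota(y^{m_y}_\pm)=D-n,\qquad i(z_\pm^{m_z})=D+n-1,\quad\iota(z_\pm^{m_z})=D+n-2 .
\]
\end{prop}
\begin{proof}
There is a visible level, because $A(T^-)$ and $A(T^+)$ have different degrees. The generator $u$ extends to the level of $y$ and has a nonzero germ there, so $D_y=D$.

Let $T'$ be a mirror of $T$, and set $T_1=T'-T$. The errors of $-T'$ and of $-T_1$ are close to those of $T$ and to twice those of $T$. Hence $y$ is also at the first visible level near $-T'$ and near $-T_1$. Let $m_1$ and $D_1$ be the values of $m_y$ and $D$ for $T_1$. The generator $v$ of $A(-T'-\delta)$ extends to the level of $y$. Since $u'u$ is a generator, $uv\ne0$. So $uv$ generates $A(-m_1a_y)=A(-T_1^+)$, which by duality has degree $-D_1$. It has a nonzero germ at one of the two chords of duration $-m_1a_y$, say the one that starts at $y_+$. This has two consequences.

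First, by duality, $C^{D_1+n-1}(y^{m_1}_+)\ne0$. So $D_1$ is the value of $D_y$ for $T_1$. By Lemma~\ref{thm:recurrence}, $j(y_+^{m_1})=D_1+n$, and this chord is a local maximum on its characteristic manifold.

Second, by Lemma~\ref{thm:local}(a), $u$ has a nonzero germ at $y^{m_y}_+$. So $i(y_+^{m_y})=D$, and this chord is a local minimum on its characteristic manifold.

By Lemma~\ref{thm:local}(b), the two facts are compatible only if the characteristic manifolds are points. Then $i(y^{m_1}_+)=D_1+n-1$, and Lemma~\ref{thm:recurrence} gives:
\[S_y(T_1)-S_y(T)=n-1.\]
The left side is at most the sum of $|\beta_\theta|$ over the irrational $\theta\in\left]0,\frac12\right[$. So the eigenspaces for these angles have total dimension $n-1$, and $y$ is irrationally elliptic.

Lemma~\ref{thm:recurrence} also shows that, from $T$ to $T_1$, the number $i-D$ increases by $n-1$ at $y_-$, and $\iota-D$ increases by $2n-2$. The first of these numbers always lies in $[0,n-1]$. The second lies in $[-n,n-2]$, because $\mathcal W_k$ has codimension $n$ in $\mathcal V_k$ and the closed trajectory has nullity $2$. So both take their lowest values at $T$ and their highest values at $T_1$. This proves the claims on $y$.

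The orbit $z$ is at the first visible level for $T'$. Apply the same argument to $T'$, and note that the signs which define $S_z$ at $T$ are opposite to those at $T'$. This gives the claims on $z$ with $D_z$ in place of $D$. Finally $D_z=D$, because the level of $z$ creates the generator of $A^{D+n}(T^+)$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
The orbits $y$ and $z$ are distinct, since their indices differ. By \eqref{eq:exact}, each of their levels raises the degree of $A$ by $1$, while the whole window raises it by $n$. So for $n\ge3$ there is a third orbit. Two nondegenerate brake orbits with commensurable actions would have nonzero critical groups at a common level, against Corollary~\ref{thm:rankone}.
\end{proof}

\section{Proof of Theorems~B and~C. A discussion of the assumptions.}
\subsection{From paths to loops}
Assume now that there are finitely many periodic orbits. By Proposition~\ref{thm:formal}(b) and Lemma~\ref{thm:local}(d), $\dim B(t)$ is bounded. Let $d_B$ be its maximum, attained on an open interval $I$ of positive numbers. As in \cite{CGG}, Proposition~\ref{thm:formal}(c,d) shows that $\dim B=d_B$ on all the intervals $\pm2^rI$, $r\ge0$.

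The critical group of a nondegenerate critical circle $\gamma$ is the cohomology of the Thom space of its negative bundle. Let $\vartheta_\gamma\in C^{\iota(\gamma)}(\gamma)$ be the Thom class.

\begin{lem}\label{thm:thom}
Let $\gamma$ be a closed trajectory of duration $t\ne0$ that covers a nondegenerate periodic orbit $2^hm$ times, with $m$ odd. If $h>0$, assume that the orbit is irrationally elliptic. If $\dim B=d_B$ near each of $t,t/2,\dots,t/2^{h+1}$, then some class in $B^{\iota(\gamma)}(t)$ has germ $\vartheta_\gamma$ along $\gamma$.
\end{lem}
\begin{proof}
We must show that $\vartheta_\gamma$ maps to zero in $B(t+\tau)$. Use equal steps, with an even number $k_0$ of them in each period, and let $\Z_2$ act by shifting half of the steps. The Smith inequality is an equality at $t+\tau$. So the Borel cohomology $\mathcal M$ at $t+\tau$ is a free $\F_2[w]$-module, and it injects into that of the fixed pair \cite{bredon}. It suffices to prove that the equivariant Thom class maps to zero in $\mathcal M$.

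If $h=0$, the action on the circle is free. The equivariant Thom class is then $w$-torsion, and we are done.

Let $h>0$, and let $\gamma'$ be the trajectory of duration $t/2$. We claim that the negative bundles of all iterates are orientable. The shift by one step agrees with the transport of orientations along the circle up to a constant sign. As $k_0$ is even, the holonomy is the sign of the determinant of the shift by one period on the negative space. This is $1$ for odd iterates and $(-1)^{\Lambda(1/2)}$ for even ones, where $\Lambda$ is the Bott function of the orbit. The number $\Lambda(\frac12)$ has the parity of the number of multipliers in $\left]-\infty,-1\right[$, see \cite{long}, and there are none. The claim follows.

The quotient of the negative bundle of $\gamma$ by that of $\gamma'$ is therefore trivial. So the equivariant Thom class restricts on the fixed set to a power of $w$ times $\vartheta_{\gamma'}$. By induction on $h$, this maps to zero. We conclude by the injectivity of the restriction.
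\end{proof}

\begin{proof}[Proof of Theorem~B]
Take $\eta$ small and then $r$ large. The number of $m\in2^r\Z$ with $ma_x\in2^rI$ is bounded independently of $r$, while the $\eta$-recurrent numbers have bounded gaps. So there is an $\eta$-recurrent $T$ with $[T-1,T+1]\subset2^rI$, such that no $m_x$ is divisible by $2^r$.

Let $D$, $y$, $z$ be as in Proposition~\ref{thm:elliptic}, and set $t_y=m_ya_y$ and $t_z=m_za_z$. Then $0<t_z-t_y<2\eta$. The trajectory along $y$ of duration $t_y$ has $i=D$ and $\iota=D-n$. Changing the sign of $F$, we see that the trajectory along $z$ of duration $-t_z$ has $i=-D$ and $\iota=-D-n$. Lemma~\ref{thm:thom} provides classes
\[U\in B^{D-n}(t_y),\qquad U'\in B^{-D-n}(-t_z),\]
whose germs along these trajectories are the Thom classes.

Let $\mathcal N\subset\mathcal V_k$ be a maximal negative subspace at $y^{m_y}_+$. Its intersection with $\mathcal W_k$ is negative and has codimension at most $n$ in $\mathcal N$. Since $\iota=i-n$, the intersection is transversal, and it is a maximal negative subspace of $\mathcal W_k$. The Gysin map is dual to transversal intersection. Hence $\langle GU,y_+^{m_y}\rangle$ is the value of the Thom class on a fiber, which is $1$. So $GU$ is the generator $u$ of $A(t_y)=A(T^-)$. In the same way, $GU'$ is the generator $u'$ of $A(-t_z)=A(-T^+)$.

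As $G$ is multiplicative, Proposition~\ref{thm:invertible} shows that $UU'$ and $U'U$ are not zero. So both generate $B(t_y-t_z)$. By Proposition~\ref{thm:formal}(a), multiplication by $U$ and multiplication by $U'$ are injective on $B(t)$ whenever $\left[t-2\eta,t\right[$ contains no level.

Let $\pi_0\le1$ be a positive lower bound for the periods of all periodic orbits. The interval $]T+3\eta,T+\frac12\pi_0[$ contains at most one level for each periodic orbit. So, for small $\eta$, it contains a number $t$ as above. Multiplication by $U'$ embeds $B(t)$ in $B(t-t_z)$, which is one-dimensional. Hence $d_B=1$, and by Proposition~\ref{thm:formal}(a,d):
\begin{equation}\label{eq:Bone}
\dim B(t)=1\quad\text{for all }t.
\end{equation}

By the exact sequence, the critical groups at any level have total dimension at most $2$. By Lemma~\ref{thm:local}(d), they come from at most one closed trajectory. A rotation and its reversal are distinct, and their iterates have the same durations and isomorphic critical groups. So these groups vanish. An orbit without the multiplier $1$ is a nondegenerate critical circle, so it cannot be a rotation.

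Finally, multiplication by $U$ is injective on $B(-4\eta)$ and on $B(4\eta)$. So $B(t_y-4\eta)$ has degree $D-n$, and $B(t_y+4\eta)$ has degree $D+n$. A nonzero critical group lies in two consecutive degrees, so it raises the degree of $B$ by $0$ or by $2$. There are therefore at least $n$ levels with nonzero critical groups in an interval of length $8\eta<\pi_0$. They belong to distinct periodic orbits, and these are brake orbits.
\end{proof}

\begin{proof}[Proof of Theorem~C]
No orbit is neutral. By Theorem~B there are no rotations, and there are at least $n$ brake orbits. As we have just seen, the degree of $B(t)$ is nondecreasing for $t>0$, starting from $n$.

Let $\gamma$ be a prime closed trajectory of duration $t$. By \eqref{eq:Bone} and Lemma~\ref{thm:thom} with $h=0$, $\iota(\gamma)$ is the degree of $B(t)$. So $\iota(\gamma)\ge n$, and beyond $t$ the degree of $B$ is at least $n+2$. By the exact sequence, every higher iterate of $\gamma$ then has $\iota\ge n+1$. The Conley--Zehnder index is $\iota+1$, see \cite{RS}. Hence the flow is dynamically convex.

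The contact form $(1-\epsilon)p\,\mathrm dq-\epsilon q\,\mathrm dp$ on $\Sigma$ has Reeb flow $\varphi^t$. Project $\Sigma$ along rays to the unit sphere, and let $\epsilon$ vary up to $\frac12$. By Gray's theorem, $\varphi^t$ is the Reeb flow of a star-shaped hypersurface of $\R^{2n}$. By \cite[Theorem~A]{CGG2}, such a flow, if nondegenerate, dynamically convex and with finitely many prime closed orbits, has at most $n+\max\{0,n-3\}$ of them.
\end{proof}

\subsection{On the assumptions}\label{sub:discussion}
The absence of neutral orbits is used only for the inequality $j(x^{m-l}_\pm)\le D_x$ of Lemma~\ref{thm:recurrence}. This inequality can fail.

\begin{example}
Let $V=q_1^2+2q_2^2+q_3^4$ in Euclidean $\R^3$, and let $x$ be the oscillation along the $q_2$-axis. The chord $x^1_+$ has no interior conjugate instant. The Jacobi fields $1$ and $t$ in the direction of $q_3$ give $b(x^1_+)=1$. So $x$ is neutral, and one finds $j(x_\pm^{m-1})=D_x+1$.
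\end{example}

This system has infinitely many brake orbits. We know of no system with a neutral orbit and finitely many brake orbits, but we cannot exclude one.

Finiteness of the set of rotations is needed for a different reason. For loops, one level raises the degree by at most $2$. For paths we have no such bound: by Proposition~\ref{thm:invertible} a window raises the degree of $A$ by $n$, but a degenerate brake orbit might account for several of these $n$ units. This is what separates Theorem~A from Seifert's bound.

\end{document}
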